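\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fil}{\mathsf{Fil}}
\newcommand{\Ar}{\mathsf{Ar}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ddd}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
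\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\www}{\mathcal{W}}

\begin{document}

\title[Invisible obstructions and non-Fourier--Mukai functors]{Hochschild cohomology, invisible obstructions and non-Fourier--Mukai functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orlov (1997) proved that fully faithful exact functors between derived categories of smooth projective varieties are Fourier--Mukai functors. Rizzardo, Van den Bergh and Neeman (2019) found an exact functor which is not, and further examples have since been obtained for special varieties. In this paper we determine the pairs $X, Y$ for which every exact functor $D^b(X) \to D^b(Y)$ is Fourier--Mukai: over any field, this happens only if $X$ or $Y$ is a point. Over an algebraically closed field, we show moreover that every $X$ of dimension at least three has an exact endofunctor which does not agree with any Fourier--Mukai functor even on objects. The constructions rest on Lowen's interpretation of the characteristic morphism as an obstruction.
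\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. By a \emph{variety} we mean a smooth, projective, geometrically connected $k$-scheme, and we write $D(X)$ for its bounded derived category of coherent sheaves. A kernel $K \in D(X \times Y)$ defines an exact functor
$$\Phi_K: D(X) \longrightarrow D(Y): A \longmapsto \pr_{2\ast}(K \otimes \pr_1^{\ast}A).$$
An exact functor isomorphic to some $\Phi_K$ is called a \emph{Fourier--Mukai functor}. By Orlov's theorem \cite{orlov}, fully faithful exact functors are of this kind, and for a long time the same was expected of all exact functors (see \cite{bll}, \cite{cssurvey}).

The first counterexample, from a three-dimensional quadric to $\PP^4$, is due to Rizzardo, Van den Bergh and Neeman \cite{rvn}. K\"ung extended it to quadrics of higher odd dimension \cite{kung}, and Vologodsky constructed an endofunctor in positive characteristic \cite{vologodsky}. Raedschelders, Rizzardo and Van den Bergh showed that a variety of dimension at least three \emph{with a tilting bundle} is the source of a counterexample, the target being constructed for the purpose \cite{rrv}. Recently, Canonaco and Ornaghi obtained an example from $\PP^2$ to $\PP^1$ by means of non-isomorphic octahedra \cite{co}.

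These results leave open for which $X$ and $Y$ the original expectation is correct. As far as we know, no counterexample was available whose source is a curve or, in characteristic zero, a K3 surface or an abelian variety. Our first theorem gives the complete answer.

\begin{theorem}\label{main1}
Let $X$ and $Y$ be varieties over an arbitrary field. Every exact functor $D(X) \to D(Y)$ is Fourier--Mukai if and only if $X$ or $Y$ is a point.
\end{theorem}

An exact functor is a couple $(F, \theta)$, where $\theta$ is an isomorphism expressing that $F$ commutes with the shift, and isomorphisms of exact functors have to respect $\theta$. In the examples proving Theorem \ref{main1}, it is $\theta$ which is at fault. From dimension three on, we obtain much stronger statements.

\begin{theorem}\label{main2}
Let $k$ be algebraically closed and let $X$ and $Y$ be varieties of dimension at least three.
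\begin{enumerate}
\item There is an exact functor $F: D(X) \to D(X)$ for which no kernel $K$ satisfies $\Phi_K(A) \cong F(A)$ for all objects $A$.
\item There is an exact functor $D(X) \to D(Y)$ whose underlying additive functor is not isomorphic to any $\Phi_K$.
\end{enumerate}
\end{theorem}

Our starting point is Lowen's paper \cite{lowen}. There it is shown that, for a Hochschild class $c$ of degree two, the value $c_A \in \Ext^2(A,A)$ of the characteristic morphism is the obstruction to deforming the object $A$ along $c$. The proof extends $c$ to twisted complexes by inserting the twisting differential into $c$, so that the obstruction is triangular whenever the differential is. In \S \ref{secsection} we apply this idea to a class of high degree and to the filtration of a complex by its truncations. The triangular obstructions then vanish for degree reasons, and all objects can be deformed at once by an exact functor (Theorem \ref{section}). Such a class is, so to speak, invisible to the triangulated category. A functor of this type is also the main ingredient of \cite{rvn}, where it is obtained differently.

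The new step is taken in \S \ref{secresidue}. For $X$ of dimension $n \geq 3$ and a point $z \in X$, we factor an invisible class as
\begin{equation}\label{eqintro}
\OO_{\Delta} \longrightarrow \OO_{(z,z)} \longrightarrow \Delta_{\ast}\omega_X^{\otimes 2}[2n].
\end{equation}
The composition is nonzero, so \eqref{eqintro} is not a complex of kernels. It nevertheless has a convolution as an exact functor, and this functor proves Theorem \ref{main2}(1). No tilting bundle and no auxiliary target are needed.

In dimensions one and two there is no room for such classes. In \S \ref{secdefo} we deform the isomorphism $\theta$ instead, and compute the obstruction to deforming a distinguished triangle along with it. As in \cite{co}, we pass through the quiver $A_3$, and our basic diagram is modelled on an example of K\"unzer \cite{kunzer}. We show that the resulting deformation can be placed between any two varieties of positive dimension without becoming trivial.

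The analogue of Theorem \ref{main2}(1) is false for $\PP^1$ (Remark \ref{remline}). We do not know the answer to the following.

\begin{question}
For which curves and surfaces do the conclusions of Theorem \ref{main2} hold?
\end{question}

\section{Exact functors and kernels}

In this section we fix conventions and collect three elementary facts about kernels. All categories and functors are $k$-linear. Pullbacks, pushforwards and tensor products of complexes are derived.

\subsection{A word on enhancements}

We use $k$-linear stable $\infty$-categories \cite{lurie} as enhancements; pretriangulated dg categories would do equally well. For such a category $\ddd$ we write $\Ho(\ddd)$ for the triangulated homotopy category, $\RHom$ for the mapping complexes, and $\Hom = H^0\RHom$. An exact functor between homotopy categories is \emph{enhanced} if it is isomorphic, as an exact functor, to one induced by a $k$-linear exact functor of $\infty$-categories. The category $D(X)$ carries its standard enhancement. Fourier--Mukai functors are enhanced, and a morphism $u$ of kernels induces a transformation of the enhanced functors, whose components we denote by $u_A$. Conversely, enhanced functors $D(X) \to D(Y)$ are Fourier--Mukai \cite{toen}.

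\subsection{Reading off a kernel}

Let $\OO_X(1)$ be very ample. For a coherent sheaf $\GG$ on $X \times Y$, put $\GG_N = R^0\pr_{2\ast}(\GG \otimes \pr_1^{\ast}\OO_X(N))$. By Serre's theorems, $\GG$ is determined by the graded module $\bigoplus_{N \gg 0} \GG_N$, and for $K \in D(X \times Y)$ we have
\begin{equation}\label{eqserre}
\HH^i(\Phi_K(\OO_X(N))) \cong \HH^i(K)_N \qquad (N \gg 0),
\end{equation}
naturally with respect to the morphisms $\OO_X(N) \to \OO_X(N')$. In particular, the functor determines the cohomology sheaves of its kernel, as observed in \cite{csunique}.

\begin{lemma}\label{box}
Let $x \in X$ and $y \in Y$ be rational points and let $u: \OO_{(x,y)} \to K$ be a nonzero morphism in $D(X \times Y)$. Then $u_{\OO_x} \neq 0$.
\end{lemma}

\begin{proof}
We have $\OO_{(x,y)} = \OO_x \boxtimes \OO_y$. Adjunction gives an isomorphism $\Hom(\OO_{(x,y)}, K) \cong \Hom(\OO_y, \Phi_K(\OO_x^{\vee}))$ which is natural in $K$. By naturality, the image of $u$ factors through $u_{\OO_x^{\vee}}$, which is therefore nonzero. Finally, $\OO_x^{\vee}$ is a shift of $\OO_x$.
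\end{proof}

The next lemma is a triangulated form of Miyata's theorem \cite{miyata}.

\begin{lemma}\label{split}
Let $P \to Q \to R \xrightarrow{\zeta} P[1]$ be a distinguished triangle in $D(Y)$. If $Q \cong P \oplus R$, then $\zeta = 0$.
\end{lemma}

\begin{proof}
Put $h(-) = \sum_i \dim \Hom(R, -[i])$. The long exact sequence gives $h(Q) = h(P) + h(R) - 2r$, where $r$ is the rank of composition with $\zeta$ on $\bigoplus_i\Hom(R,R[i])$. Hence $r = 0$ and $\zeta = \zeta \circ 1_R = 0$.
\end{proof}

\section{An exact section to deformed objects}\label{secsection}

Let $\ddd$ be a $k$-linear stable $\infty$-category, $E$ an exact endofunctor and $c: \id \to E$ a natural transformation. Thus $c$ is a Hochschild class with coefficients in $E$, and $A \mapsto c_A$ is its image under the characteristic morphism. This section is devoted to deforming all the objects of $\ddd$ along $c$ simultaneously.

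\subsection{Deformed objects}\label{pardeformed}

We turn the main theorem of \cite{lowen} into a definition.

\begin{definition}
A \emph{$c$-deformation} of $A \in \ddd$ is a nullhomotopy of $c_A$. The category of $c$-deformed objects is the pullback
$$\ddd_c = \ddd \times_{\Ar(\ddd)} (\ddd \times \ddd),$$
where $\Ar(\ddd)$ is the category of arrows, $A \in \ddd$ is sent to $c_A$, and $(A,B) \in \ddd \times \ddd$ is sent to $0: A \to B$.
\end{definition}

The category $\ddd_c$ is $k$-linear and stable. The forgetful functor $U: \ddd_c \to \ddd$ is exact and conservative, and $A$ lies in its essential image if and only if $c_A = 0$ in $\Ho(\ddd)$. By construction, the transformation $cU: U \to EU$ comes with a nullhomotopy.

The mapping complex between the zero arrows $A \to EA$ and $B \to EB$ is
$$\RHom(A,B) \oplus \RHom(EA,EB) \oplus \RHom(A,EB)[-1],$$
and the first two summands come from $\ddd \times \ddd$. Hence, for objects $\tilde{A}, \tilde{B}$ of $\ddd_c$ over $A, B$, we have a fibre sequence
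\begin{equation}\label{eqfibre}
\RHom(\tilde{A}, \tilde{B}) \longrightarrow \RHom(A,B) \longrightarrow \RHom(A,EB)[-1].
\end{equation}

\subsection{Filtered objects}

Let $\Fil(\ddd)$ be the stable category of diagrams $\cdots \to A_i \to A_{i+1} \to \cdots$ in $\ddd$ which are zero for $i \ll 0$ and constant, with value $A_{\infty}$, for $i \gg 0$. Put $\gr_iA = \cone(A_{i-1} \to A_i)$. These objects play the r\^ole of one-sided twisted complexes. Both $E$ and $c$ act termwise on $\Fil(\ddd)$. Since forming diagram categories commutes with pullbacks and $U$ is conservative, we have $\Fil(\ddd)_c = \Fil(\ddd_c)$.

An object $A \in \Fil(\ddd)$ is a finite extension of the diagrams which are zero below some $i$ and constant with value $\gr_iA$ from $i$ on. The mapping complex from such a diagram to $B$ is $\RHom(\gr_iA, B_i)$. Consequently:
\begin{enumerate}
\item[(a)] $\RHom(A,B)$ is a finite extension of the $\RHom(\gr_iA, \gr_jB)$ with $j \leq i$;
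\item[(b)] the cone of $\RHom(A,B) \to \RHom(A_{\infty}, B_{\infty})$ is a finite extension of the $\RHom(\gr_iA, \gr_jB)$ with $j > i$.
\end{enumerate}

From now on we suppose that $\ddd$ has a bounded t-structure whose heart $\aaa$ satisfies
\begin{equation}\label{eqhyp}
\Hom(M, EN[r]) = 0 \quad \text{for all } M, N \in \aaa \text{ and } r \geq -2.
\end{equation}
For a nondecreasing function $d: \Z \to \Z$, we say that $A \in \Fil(\ddd)$ is \emph{of type $d$} if $\gr_iA \in \aaa[-d(i)]$ for all $i$.

\begin{lemma}\label{lift}
Every object of type $d$ lifts to $\Fil(\ddd_c)$. If $\tilde{A}, \tilde{B}$ lift objects $A, B$ of type $d$, then $\Hom(\tilde{A}, \tilde{B}) \to \Hom(A,B)$ is bijective.
\end{lemma}

\begin{proof}
By (a), the complex $\RHom(A,EB)$ is a finite extension of complexes $\RHom(M,EN)[d(i) - d(j)]$ with $M, N \in \aaa$ and $j \leq i$. By \eqref{eqhyp}, it has no cohomology in degrees $\geq -2$. Taking $B = A$ we find $c_A = 0$. The second statement follows from \eqref{eqfibre} applied to $\Fil(\ddd)$.
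\end{proof}

Let $\www \subset \Ho(\Fil(\ddd_c))$ be the full subcategory of objects lying over an object of type $\id_{\Z}$. Let $V: \www \to \Ho(\ddd_c)$ be the functor $P \mapsto P_{\infty}$.

\begin{lemma}\label{equiv}
The functor $UV: \www \to \Ho(\ddd)$ is an equivalence.
\end{lemma}

\begin{proof}
For $A \in \ddd$, the diagram $(\tau^{\leq i}A)_i$ is of type $\id_{\Z}$. For two objects of this type, the complexes in (b) have cohomology in degrees $\geq 1$ only, so $\Hom(A,B) = \Hom(A_{\infty}, B_{\infty})$. It remains to apply Lemma \ref{lift}.
\end{proof}

\subsection{The section}

\begin{theorem}\label{section}
Under hypothesis \eqref{eqhyp}, there is an exact functor $\Lambda: \Ho(\ddd) \to \Ho(\ddd_c)$ with $U\Lambda \cong \id$.
\end{theorem}

\begin{proof}
The formula $(TP)_i = P_{i+1}[1]$ defines an autoequivalence $T$ of $\www$, and there is a canonical isomorphism $VT \cong [1]V$. By Lemma \ref{equiv}, we may transport the triangulation of $\Ho(\ddd)$ to $(\www, T)$ along $UV$. We put $\Lambda = V(UV)^{-1}$, and we have to show that $V$ is exact.

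Let $f: A \to B$ be a morphism in $\Ho(\ddd)$. It suffices to find a sequence $P \to P' \to P'' \to TP$ in $\www$ whose first arrow lies over $f$ and whose image under $V$ is distinguished. Indeed, such a sequence is distinguished in $\www$ because $U$ is exact, and every distinguished triangle of $\www$ is then isomorphic to one of these.

Let $N^i$, $I^i$ and $Q^i$ be the kernel, the image and the cokernel of $H^i(f)$. We refine the truncations of $A$ and $B$ by putting
\begin{align*}
A_{3i-2} &= \fib(\tau^{\leq i}A \to I^i[-i]), & A_{3i-1} &= A_{3i} = \tau^{\leq i}A, \\
B_{3i-1} &= \fib(\tau^{\leq i}B \to Q^i[-i]), & B_{3i} &= B_{3i+1} = \tau^{\leq i}B.
\end{align*}
Both filtered objects are of type $d$, where $d(a) = \lceil a/3 \rceil$.

If $d(a) = i$, then $A_a \in \ddd^{\leq i}$ and $\cone(B_a \to B) \in \ddd^{\geq i}$. The map between these two objects induced by $f$ vanishes on $H^i$, hence it is zero. So $A_a \to B$ factors through $B_a$. For degree reasons this factorization is unique, and so is the one through $B_{a+1}$. We thus obtain a commutative ladder in $\Ho(\ddd)$. Choosing a homotopy for each square, we get a morphism $A_{\bullet} \to B_{\bullet}$ in $\Fil(\ddd)$ over $f$. It is invertible on $\gr_{3i-1}$, as one sees on $H^i$. Hence, with $C_{\bullet}$ denoting its cone, the graded pieces are as follows:
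$$\begin{array}{c|ccc}
 & \gr_{3i-2} & \gr_{3i-1} & \gr_{3i} \\ \hline
A_{\bullet} & N^i[-i] & I^i[-i] & 0 \\
B_{\bullet} & 0 & I^i[-i] & Q^i[-i] \\
C_{\bullet} & N^i[1-i] & 0 & Q^i[-i]
\end{array}$$
By Lemma \ref{lift}, the morphism lifts to $\Fil(\ddd_c)$, where we complete it to a cofibre sequence
\begin{equation}\label{eqcofibre}
\tilde{A} \longrightarrow \tilde{B} \longrightarrow \tilde{C} \longrightarrow \tilde{A}[1].
\end{equation}

For a filtered object $P$, put $(R_rP)_i = P_{3i+r}$. There are natural maps $R_rP \to R_{r+1}P$ inducing the identity of $P_{\infty}$. The three zeroes in the table show that
$$R_0\tilde{B} \to R_1\tilde{B}, \qquad R_1\tilde{C} \to R_2\tilde{C}, \qquad R_2\tilde{A}[1] \to R_3\tilde{A}[1] = TR_0\tilde{A}$$
are equivalences. The table also shows that $R_0\tilde{A}$, $R_0\tilde{B}$ and $R_1\tilde{C}$ belong to $\www$. So we obtain a sequence
$$R_0\tilde{A} \longrightarrow R_0\tilde{B} \cong R_1\tilde{B} \longrightarrow R_1\tilde{C} \cong R_2\tilde{C} \longrightarrow R_2\tilde{A}[1] \cong TR_0\tilde{A}$$
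in $\www$. Its image under $V$ is the value of \eqref{eqcofibre} at $\infty$, which is distinguished.
\end{proof}

\begin{remark}
For $D(X)$ and $E = (L \otimes -)[m]$ with $L$ a line bundle, \eqref{eqhyp} holds as soon as $m \geq \dim X + 3$. In the same range, \cite{rvn} constructs an exact functor to the derived category of an $A_{\infty}$-deformation of $X$. Theorem \ref{section} should be regarded as a variant of that result.
\end{remark}

\section{Convolutions}\label{secresidue}

In this section $k$ is algebraically closed. We apply Theorem \ref{section} to a Hochschild class which factors through a point, and we prove Theorem \ref{main2}.

\subsection{The functor attached to a point}\label{parpoint}

Let $Z$ be a variety of dimension $n \geq 3$, let $z$ be a closed point with ideal sheaf $\II$, and let $L$ be a line bundle. On $Z \times Z$ we have a triangle
\begin{equation}\label{eqpoint}
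\OO_{\Delta} \xrightarrow{\ \alpha\ } \OO_{(z,z)} \xrightarrow{\ j\ } \Delta_{\ast}\II[1] \longrightarrow \OO_{\Delta}[1].
\end{equation}
By Serre duality, $\Hom(\OO_{(z,z)}, \Delta_{\ast}L[2n])$ is one-dimensional. Let $\beta$ be a generator.

\begin{proposition}\label{convolution}
There is an exact functor $F_L: D(Z) \to D(Z)$ with natural distinguished triangles
\begin{equation}\label{eqconv}
(L \otimes A)[2n-1] \longrightarrow F_L(A) \longrightarrow (\II \otimes A)[1] \xrightarrow{\ \zeta_A\ } (L \otimes A)[2n]
\end{equation}
such that $\zeta_A \circ j_A = \beta_A$.
\end{proposition}

\begin{proof}
Let $\ddd$ be the enhancement of $D(Z)$, with its standard t-structure. Put $E = (L \otimes -)[2n]$ and $c = \beta\alpha$. For sheaves $M, N$ and $r \geq -2$ we have $\Ext^{2n+r}(M, L \otimes N) = 0$, since $2n + r > n$. So \eqref{eqhyp} holds.

The nullhomotopy of $cU$ from \S \ref{pardeformed} extends $\beta U$ over the cone of $\alpha U$. This yields a transformation $\zeta: (\II \otimes U(-))[1] \to EU$ of exact functors $\ddd_c \to \ddd$ with $\zeta \circ jU = \beta U$. Its fibre is again an exact functor $\ddd_c \to \ddd$. We put $F_L = \fib(\zeta) \circ \Lambda$, with $\Lambda$ as in Theorem \ref{section}.
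\end{proof}

\subsection{Endofunctors}

For $L = \omega^{\otimes 2}$, the class $\beta\alpha$ generates the top Hochschild cohomology group used in \cite{rvn} and \cite{rrv}. The following is Theorem \ref{main2}(1).

\begin{theorem}\label{endo}
Take $Z = X$ and $L = \omega_X^{\otimes 2}$. There is no kernel $K$ such that $\Phi_K(A) \cong F_L(A)$ for all line bundles $A$ and all structure sheaves $A$ of closed points.
\end{theorem}

\begin{proof}
Suppose $K$ is such a kernel. We first determine its cohomology sheaves. For $y \neq z$, the complex $F_L(\OO_y)$ is supported at $y$ by \eqref{eqconv}. As $\Phi_K(\OO_y)$ is the restriction of $K$ to $\{y\} \times X$, the support of $K$ lies in $\Delta \cup (\{z\} \times X)$. Put $\GG = \HH^i(K)$. By \eqref{eqserre} and \eqref{eqconv},
$$\GG_N \cong \JJ(N) \qquad (N \gg 0),$$
where $\JJ = \II$ for $i = -1$, $\JJ = L$ for $i = 1-2n$, and $\JJ = 0$ otherwise. In the last case $\GG = 0$.

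In the first two cases $\GG_N$ is torsion free of rank one. A nonzero subsheaf $\GG' \subset \GG$ has $0 \neq \GG'_N \subset \GG_N$ for $N \gg 0$, so its support dominates the second factor. Hence the associated points of $\GG$ are among the generic points of $\Delta$ and $\{z\} \times X$. The lengths of $\GG$ at these two points add up to the rank of $\GG_N$, which is one. It follows that $\GG$ is the pushforward of a sheaf on one of the two reduced components. If this were $\{z\} \times X$, then $\GG_N$ would be independent of $N$, whereas $\det \JJ(N)$ is not. So $\GG$ lives on $\Delta$, and $\GG \cong \Delta_{\ast}\JJ$.

We thus have a triangle
$$\Delta_{\ast}L[2n-1] \longrightarrow K \longrightarrow \Delta_{\ast}\II[1] \xrightarrow{\ e\ } \Delta_{\ast}L[2n].$$
The object $\Delta_{\ast}L[2n]$ is the image of $\OO_{\Delta}$ under the Serre functor of $X \times X$. Therefore
$$- \circ \alpha: \Hom(\OO_{(z,z)}, \Delta_{\ast}L[2n]) \longrightarrow \Hom(\OO_{\Delta}, \Delta_{\ast}L[2n])$$
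is dual to the bijection $\Hom(\OO_{\Delta}, \OO_{\Delta}) \to \Hom(\OO_{\Delta}, \OO_{(z,z)})$. Since $ej\alpha = 0$, we get $ej = 0$. By \eqref{eqpoint}, $e$ factors through $\OO_{\Delta}[1]$. Hence $e_{\OO_z}$ factors through an element of $\Ext^{2n-1}(\OO_z, \OO_z) = 0$, and
$$\Phi_K(\OO_z) \cong (L \otimes \OO_z)[2n-1] \oplus (\II \otimes \OO_z)[1].$$
On the other hand, $\beta_{\OO_z} \neq 0$ by Lemma \ref{box}, so $\zeta_{\OO_z} \neq 0$. By Lemma \ref{split}, $F_L(\OO_z)$ is not isomorphic to this direct sum.
\end{proof}

\subsection{Arbitrary source and target}

Let $X$ and $Y$ have dimension at least three. Put $W = X \times Y$ and $w = \dim W$, and embed $W$ in a projective space. Let $Z \subset W$ be a general linear section of dimension three, with projections $p: Z \to X$ and $q: Z \to Y$ and normal bundle $\NN$. By Bertini's theorem $Z$ is a variety.

The maps $p$ and $q$ are generically unramified. Indeed, the couples formed by a point of $W$ and a linear subspace of codimension $w-3$ through it make up an irreducible variety. On it, it is a nonempty open condition that the two tangent spaces meet in a three-dimensional space which projects injectively to both factors. We choose $z \in Z$ such that $p$ and $q$ are unramified at $z$ and the fibre of $p$ over $x = p(z)$ is finite. Sheaves on $Z$ will also be viewed as sheaves on $W$.

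\begin{lemma}\label{local}
Put $L = \OO_Z(-r)$ with $r \gg 0$. Every morphism $e: \II[1] \to L[6]$ in $D(W)$ vanishes on every affine open subset of $W$.
\end{lemma}

\begin{proof}
The map $\Ext^6_W(\OO_z, L) \to \Ext^6_W(\OO_Z, L)$ is Serre dual to
$$\Ext_W^{w-6}(L, \OO_Z \otimes \omega_W) \longrightarrow \Ext_W^{w-6}(L, \OO_z \otimes \omega_W).$$
By the local Koszul resolution of $\OO_Z$ and Serre vanishing, the latter is the evaluation at $z$ of the global sections of $\wedge^{w-6}\NN \otimes \omega_W(r)$. It is surjective for $r \gg 0$, so the first map is injective.

Now consider the triangle $\OO_Z \to \OO_z \to \II[1] \to \OO_Z[1]$. By the injectivity just proven, $e$ vanishes on $\OO_z$, so it factors through some $e' \in \Ext^5_W(\OO_Z, L)$. On an affine open, $e'$ is determined by the section of $\mathcal{E}xt^5_W(\OO_Z, L) = \wedge^5\NN(-r)$ which it defines. For $r \gg 0$, this vector bundle on $Z$ has no nonzero global sections.
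\end{proof}

The following is Theorem \ref{main2}(2).

\begin{theorem}
For $L$ as in Lemma \ref{local}, the exact functor $F = q_{\ast}F_Lp^{\ast}: D(X) \to D(Y)$ is not isomorphic, as an additive functor, to any $\Phi_K$.
\end{theorem}

\begin{proof}
Suppose $F \cong \Phi_K$. By \eqref{eqconv}, for $N \gg 0$ the only nonzero cohomology sheaves of $F(\OO_X(N))$ are $\II_N$ in degree $-1$ and $L_N$ in degree $-5$, naturally in $\OO_X(N)$. By \eqref{eqserre}, $K$ is the fibre of a morphism $e: \II[1] \to L[6]$ in $D(W)$.

The source and the target of $e \otimes \pr_1^{\ast}\OO_x$ are supported on the finite set $p^{-1}(x)$. Restriction to an affine neighbourhood of this set is fully faithful on such complexes. So $e_{\OO_x} = 0$ by Lemma \ref{local}, and
$$F(\OO_x) \cong q_{\ast}(L \otimes p^{\ast}\OO_x)[5] \oplus q_{\ast}(\II \otimes p^{\ast}\OO_x)[1].$$
Lemma \ref{split} gives $q_{\ast}\zeta_{p^{\ast}\OO_x} = 0$, whence $q_{\ast}\beta_{p^{\ast}\OO_x} = 0$. This is the component at $\OO_x$ of the morphism of kernels $(p \times q)_{\ast}\beta: \OO_z \to L[6]$. By Lemma \ref{box}, $(p \times q)_{\ast}\beta = 0$.

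Since $\Ext^7$ vanishes for sheaves on $Z \times Z$, composing $\beta$ with a surjection $\Delta_{\ast}L \to \OO_{(z,z)}$ gives a generator of $\Ext^6(\OO_{(z,z)}, \OO_{(z,z)})$. The Ext algebra of a smooth point is the exterior algebra on its tangent space, and on these algebras $(p \times q)_{\ast}$ is induced by the tangent map of $p \times q$. As the tangent map at $(z,z)$ is injective, the generator has a nonzero image. This is a contradiction.
\end{proof}

\begin{remark}\label{remline}
Every exact functor $F: D(\PP^1) \to D(Y)$ agrees with a Fourier--Mukai functor on objects. Indeed, $D(\PP^1)$ is the derived category of the Kronecker quiver $\OO \rightrightarrows \OO(1)$. As there are no relations, some enhanced functor agrees with $F$ on this quiver. Moreover, every object is a sum of shifts of cones of maps $\OO^a \to \OO(1)^b$.
\end{remark}

\section{Deformations of exact functors}\label{secdefo}

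In this section $k$ is again arbitrary. We construct a first order deformation of an exact functor on the derived category of the quiver $A_3$, and we deduce Theorem \ref{main1}.

\subsection{The obstruction}

Let $(\Phi, \theta): \sss \to \ttt$ be an exact functor, with $\theta: \Phi[1] \cong [1]\Phi$, and let $t$ be an endomorphism of this exact functor. For $P \in \ttt$ we write $P_{\epsilon} = k[\epsilon] \otimes_k P = P \oplus \epsilon P$, where $\epsilon^2 = 0$.

\begin{definition}
The \emph{deformation} $\Phi^t$ of $\Phi$ is the functor $A \mapsto \Phi(A)_{\epsilon}$, together with the isomorphism $\theta \circ (1 + \epsilon t)$. A morphism $f: A \to B$ in $\sss$ is \emph{unobstructed} if
$$t \circ \Phi(f) = \Phi(f) \circ h \circ \Phi(f) \quad \text{for some } h: \Phi(B) \to \Phi(A).$$
\end{definition}

\begin{lemma}\label{obstruction}
If one of the three arrows of a distinguished triangle is unobstructed, then $\Phi^t$ takes this triangle to a distinguished one.
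\end{lemma}

\begin{proof}
The conclusion is invariant under rotation, so we may assume that the third arrow is unobstructed. Let $P \xrightarrow{u} Q \xrightarrow{v} R \xrightarrow{w} P[1]$ be the image under $\Phi$, and write $wt = whw$. The image under $\Phi^t$ is $(u, v, w(1 + \epsilon hw))$. Since $wv = 0$, the automorphism $1 + \epsilon hw$ of $R_{\epsilon}$ identifies it with the sum of two copies of $(u,v,w)$.
\end{proof}

\begin{remark}
The deformation $\Phi^t$ corresponds to the Hochschild $1$-cocycle $f \mapsto |f|\, t\,\Phi(f)$ on the graded category of $\sss$. View a triangle as a complex which is periodic up to shift. Inserting its differential into the cocycle, as in \cite{lowen}, gives $(0,0,wt)$. Lemma \ref{obstruction} provides a nullhomotopy of this obstruction.
\end{remark}

Multiplication by $\epsilon$ and reduction modulo $\epsilon$ are compatible with the shift isomorphisms. They form an objectwise split sequence
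\begin{equation}\label{eqext}
0 \longrightarrow \Phi \longrightarrow \Phi^t \longrightarrow \Phi \longrightarrow 0.
\end{equation}

\subsection{The quiver $A_3$}\label{parquiver}

Let $\sss$ be the bounded derived category of finite dimensional representations of $\bullet \to \bullet \to \bullet$. The indecomposable projectives form a chain
$$P_1 = (0 \to 0 \to k) \ \subset\ P_2 = (0 \to k \to k) \ \subset\ P_3 = (k \to k \to k).$$
Put $P_0 = 0$. Up to shift, the indecomposable objects are the six quotients $P_{ij} = P_j/P_i$ with $0 \leq i < j \leq 3$. Since the quiver has no relations, we have the following standard fact.
\begin{itemize}
\item[$(\ast)$] For $\ddd$ stable and $k$-linear, every pair of composable arrows in $\Ho(\ddd)$ is the image of $P_{\bullet} = (P_1 \to P_2 \to P_3)$ under an enhanced functor $\sss \to \Ho(\ddd)$. Two enhanced functors with isomorphic values on $P_{\bullet}$ are isomorphic as exact functors.
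\end{itemize}

The natural maps give six distinguished triangles:
\begin{align*}
T_{ijl}&: \ P_{ij} \to P_{il} \to P_{jl} \to P_{ij}[1] \qquad (0 \leq i < j < l \leq 3), \\
T'&: \ P_{02} \to P_{03} \oplus P_{12} \to P_{13} \to P_{02}[1], \\
T''&: \ P_{02} \to P_{13} \to P_{23} \oplus P_{01}[1] \to P_{02}[1].
\end{align*}
The next lemma is closely related to the description of exact functors by octahedra in \cite{co}.

\begin{lemma}\label{six}
Every distinguished triangle in $\sss$ is isomorphic to a direct sum of rotations of these six triangles and of triangles $A \xrightarrow{1} A \to 0 \to A[1]$.
\end{lemma}

\begin{proof}
Every arrow of $\sss$ is represented by a chain map, hence by an object of the bounded derived category of $kA_3 \otimes kA_2$. This algebra is derived equivalent to a path algebra of type $E_6$ (see \cite{ladkani}). So its derived category has exactly $36$ indecomposable objects up to shift (see \cite{happel}).

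Consider the $18$ arrows $0 \to P_{ij}$, $P_{ij} \to 0$ and $1_{P_{ij}}$, together with the $18$ arrows of the six triangles. Inspection of sources and targets shows that no two are isomorphic up to shift. The first $18$ are clearly indecomposable. Each of the six triangles contains a nonzero arrow between indecomposable objects, and such an arrow is indecomposable. A decomposition of one arrow of a triangle decomposes the triangle and hence the other two arrows. So the last $18$ are indecomposable as well.

Lifts of these $36$ arrows therefore exhaust the indecomposable objects up to shift. Every arrow of $\sss$ is thus a direct sum of shifts of arrows in our list, and the lemma follows.
\end{proof}

Now let $Y$ be a variety of positive dimension. Choose a closed point $y$ and a regular system of parameters $t, t_2, \dots, t_m$ of $\OO_{Y,y}$. Put $R = \OO_{Y,y}/(t^3, t_2, \dots, t_m)$ and let $M$ be the corresponding skyscraper sheaf. Then $\End(M) = R$, and in $R$ we have
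\begin{equation}\label{eqann}
\mathrm{Ann}(t) = t^2R, \qquad \mathrm{Ann}(t^2) = tR, \qquad t \notin t^2R.
\end{equation}
Let $\Phi: \sss \to D(Y)$ be the enhanced functor which sends $P_{\bullet}$ to
$$M \xrightarrow{\ t\ } M \xrightarrow{\ t\ } M$$
and acts termwise on complexes of projectives (compare \cite{kunzer}). The commutative ring $R$ acts on $\Phi$ by endomorphisms of exact functors. In particular, $\Phi^t$ is defined.

\begin{proposition}\label{exact}
The functor $\Phi^t$ is exact.
\end{proposition}

\begin{proof}
By Lemmas \ref{obstruction} and \ref{six}, it suffices to check that the first arrow $f$ of each of the six triangles is unobstructed.
\begin{enumerate}
\item For $T_{012}$ and $T_{023}$ we have $\Phi(f) = t$, and we take $h = 1$.
\item For $T_{013}$ we have $t\Phi(f) = t^3 = 0$.
\item For $T_{123}$, the source of $\Phi(f)$ is $\cone(t: M \to M)$, on which $t$ is nullhomotopic. So $t\Phi(f) = 0$.
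\item For $T'$, take $h = (1,0): M \oplus \Phi(P_{12}) \to M$. Then $h\Phi(f) = t$, so $\Phi(f)h\Phi(f) = t\Phi(f)$.
\item For $T''$ we have $\Phi(f) = vt$, where $v: M \to \cone(t^2)$ is the canonical map. So $t\Phi(f) = vt^2 = 0$. \qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{nonsplit}
The projection $\Phi^t \to \Phi$ has no section as a morphism of exact functors.
\end{proposition}

\begin{proof}
A section has the form $1 + \epsilon s$, where $s$ is a natural endomorphism of the additive functor $\Phi$. Identifying $\Phi(A[1])$ with $\Phi(A)[1]$ through $\theta$, the compatibility with shifts reads
$$s_{A[1]} = s_A[1] - t.$$
Subtracting from $s$ the action of $s_{P_1} \in R$, we may assume $s_{P_1} = 0$. Then $s_{P_1[1]} = -t$. By naturality along $P_1 \to P_2 \to P_3$ and \eqref{eqann}, both $s_{P_2}$ and $s_{P_3}$ lie in $t^2R$.

The images of $T_{012}$ and $T_{013}$ are
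$$M \xrightarrow{t} M \xrightarrow{v'} \Phi(P_{12}) \xrightarrow{w'} M[1], \qquad M \xrightarrow{t^2} M \xrightarrow{v} \Phi(P_{13}) \xrightarrow{w} M[1].$$
We have $w' = wa$, where $a$ is the image of $P_{12} \to P_{13}$. Naturality gives $s_{P_{12}}v' = v's_{P_2} = 0$ and $s_{P_{13}}v = vs_{P_3} = 0$. Hence
$$s_{P_{12}} = \eta'w', \qquad s_{P_{13}} = \eta w$$
for some morphisms $\eta', \eta$ with source $M[1]$. We compute $w\eta \in \End(M[1]) = R$ in two ways.

Naturality along $P_{13} \to P_1[1]$ gives $(w\eta + t)w = 0$. So $w\eta + t$ factors through the arrow following $w$, that is, $w\eta + t \in t^2R$.

Naturality along $P_{12} \to P_{13}$ gives $(\eta - a\eta')w' = 0$. So $\eta = a\eta' + \xi t$ for some $\xi: M[1] \to \Phi(P_{13})$, and
$$w\eta = w'\eta' + (w\xi)t.$$
As $tw' = 0$ and $t^2w = 0$, we get $w'\eta' \in t^2R$ and $w\xi \in tR$ from \eqref{eqann}. Hence $w\eta \in t^2R$.

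Together these give $t \in t^2R$, contradicting \eqref{eqann}.
\end{proof}

\subsection{From $A_3$ to varieties}

In general, $D(X)$ need not contain $\sss$ as a full subcategory. The following substitute is always available.

\begin{proposition}\label{retract}
Let $X$ be a variety of positive dimension. There are enhanced functors $\sigma: \sss \to D(X)$, $\pi: D(X) \to \sss$ and $\rho: \sss \to \sss$ such that $\pi\sigma \cong \id \oplus \rho$ as exact functors.
\end{proposition}

\begin{proof}
Let $C \subset X$ be an integral closed curve. Choose an ample line bundle $H$ on $X$ with sections $x_0, x_1$ having no common zero on $C$. To do so, first take $x_0$ nonzero on $C$, and then replace $H$ and $x_0$ by a power for which some section avoids the finitely many zeroes of $x_0$ on $C$. We obtain a finite map $\varphi = (x_0 : x_1): C \to \PP^1$.

Write $\varphi_{\ast}\OO_C = \bigoplus_i \OO(a_i)$. Since $H^0(C, H^{-1}) = 0$ and $H^0(C, \OO_C) \neq 0$, the largest $a_i$ is zero. So $\OO$ is a direct summand of $\varphi_{\ast}\OO_C$.

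Let $\sigma$ correspond under $(\ast)$ to $\OO_X \xrightarrow{x_0} H \xrightarrow{x_0} H^{\otimes 2}$. Define $\pi_0: D(\PP^1) \to \sss$ by
$$\pi_0(B) = \bigl(R\Gamma(B(-2)) \xrightarrow{x_0} R\Gamma(B(-1)) \xrightarrow{x_0} R\Gamma(B)\bigr),$$
computed with the \v{C}ech complexes of the standard cover, and put $\pi(A) = \pi_0(\varphi_{\ast}(A|_C))$. By the projection formula, the diagram $\pi\sigma(P_{\bullet})$ has
$$\pi_0(\OO) \xrightarrow{x_0} \pi_0(\OO(1)) \xrightarrow{x_0} \pi_0(\OO(2))$$
as a direct summand.

The \v{C}ech complexes occurring here are graded by the exponent of $x_1$, and all maps preserve this grading. The part of exponent zero in the \v{C}ech complex of $\OO(d)$ is acyclic for $d < 0$, and has cohomology $kx_0^d$ in degree zero for $d \geq 0$. So the part of exponent zero in the above diagram is $P_{\bullet}$. Hence $\pi\sigma(P_{\bullet}) \cong P_{\bullet} \oplus P'_{\bullet}$ for some diagram $P'_{\bullet}$. We let $\rho$ correspond to $P'_{\bullet}$ and conclude by $(\ast)$.
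\end{proof}

\begin{theorem}\label{allpairs}
Let $X$ and $Y$ be varieties of positive dimension, and let $G: D(X) \to D(Y)$ be any Fourier--Mukai functor. The exact functor $\Phi^t\pi \oplus G$ is not Fourier--Mukai.
\end{theorem}

\begin{proof}
Suppose it is. Then $\Phi^t\pi\sigma \oplus G\sigma$ is enhanced. It has the same value on $P_{\bullet}$ as the enhanced functor $(\Phi\pi\sigma)^{\oplus 2} \oplus G\sigma$. By $(\ast)$ and Proposition \ref{retract}, there is an isomorphism of exact functors
\begin{equation}\label{eqcount}
\Phi^t \oplus \Phi^t\rho \oplus G\sigma \ \cong\ \Phi^{\oplus 2} \oplus (\Phi\rho)^{\oplus 2} \oplus G\sigma.
\end{equation}

For an exact functor $\Psi: \sss \to D(Y)$, let $h(\Psi)$ be the dimension of the space of morphisms of exact functors $\Phi \to \Psi$. It is finite, because such a morphism is determined by its components at the six objects $P_{ij}$. From \eqref{eqext} we get
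$$h(\Phi^t\rho) \leq 2h(\Phi\rho) \qquad \text{and} \qquad h(\Phi^t) < 2h(\Phi).$$
The second inequality is strict since $1_{\Phi}$ does not lift to $\Phi^t$, by Proposition \ref{nonsplit}. This contradicts \eqref{eqcount}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $X$ and $Y$ have positive dimension, apply Theorem \ref{allpairs} with $G = 0$. If $X$ is a point, an exact functor $F$ is isomorphic to $F(k) \otimes_k -$. If $Y$ is a point, the cohomological functor $H^0F$ is of finite type, hence of the form $\Hom(P,-)$ with $P \in D(X)$ by \cite{bvdb}. Then $F \cong \RHom(P,-) = \Phi_{P^{\vee}}$.
\end{proof}

\begin{remark}
Taking $Y = X$ and $G = \id$ in Theorem \ref{allpairs}, we find that every variety of positive dimension has a \emph{faithful} exact endofunctor which is not Fourier--Mukai. So there is no such variety for which fullness can be dropped from Orlov's theorem.
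\end{remark}

\begin{thebibliography}{99}

\bibitem{bll} A.~Bondal, M.~Larsen and V.~Lunts, \emph{Grothendieck ring of pretriangulated categories}, Int. Math. Res. Not. (2004), no.~29, 1461--1495.

\bibitem{bvdb} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem{co} A.~Canonaco and M.~Ornaghi, \emph{New examples of non-Fourier-Mukai exact functors via non-isomorphic octahedra}, arXiv:2601.21559.

\bibitem{cssurvey} A.~Canonaco and P.~Stellari, \emph{Fourier--Mukai functors: a survey}, in: Derived categories in algebraic geometry, Eur. Math. Soc., 2012, 27--60.

\bibitem{csunique} A.~Canonaco and P.~Stellari, \emph{Non-uniqueness of Fourier--Mukai kernels}, Math. Z. \textbf{272} (2012), 577--588.

\bibitem{happel} D.~Happel, \emph{Triangulated categories in the representation theory of finite dimensional algebras}, Cambridge University Press, 1988.

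\bibitem{kung} F.~K\"ung, \emph{Twisted Hodge diamonds give rise to non-Fourier--Mukai functors}, J. Noncommut. Geom. \textbf{18} (2024).

\bibitem{kunzer} M.~K\"unzer, \emph{Nonisomorphic Verdier octahedra on the same base}, J. Homotopy Relat. Struct. \textbf{4} (2009), 7--38.

\bibitem{ladkani} S.~Ladkani, \emph{On derived equivalences of lines, rectangles and triangles}, J. Lond. Math. Soc. (2) \textbf{87} (2013), 157--176.

\bibitem{lowen} W.~Lowen, \emph{Hochschild cohomology, the characteristic morphism and derived deformations}, Compos. Math. \textbf{144} (2008), 1557--1580; arXiv:0707.2602.

\bibitem{lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{miyata} T.~Miyata, \emph{Note on direct summands of modules}, J. Math. Kyoto Univ. \textbf{7} (1967), 65--69.

\bibitem{orlov} D.~Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. \textbf{84} (1997), 1361--1381.

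\bibitem{rrv} T.~Raedschelders, A.~Rizzardo and M.~Van den Bergh, \emph{New examples of non-Fourier--Mukai functors}, Compos. Math. \textbf{158} (2022), 1254--1267.

\bibitem{rvn} A.~Rizzardo, M.~Van den Bergh and A.~Neeman, \emph{An example of a non-Fourier--Mukai functor between derived categories of coherent sheaves}, Invent. Math. \textbf{216} (2019), 927--1004.

\bibitem{toen} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007), 615--667.

\bibitem{vologodsky} V.~Vologodsky, \emph{Triangulated endofunctors of the derived category of coherent sheaves which do not admit DG liftings}, Arnold Math. J. \textbf{5} (2019).

\end{thebibliography}

\end{document}
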